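# Testing Minor-Closed Properties at the Cost of Sampling an Edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benjamini, Schramm and Shapira [STOC 2008] proved that planarity, and every other minor-closed property, can be tested with a constant number of queries in graphs of bounded degree. We remove the degree bound. Our tester works on every graph. It draws a constant number of uniformly random edges and makes a constant number of degree and neighbor queries. The result extends to every property that is closed under subgraphs and excludes a minor. With the edge sampler of Eden, Narayanan and Tětek [SOSA 2023], it gives a tester with $O(n/\sqrt m)$ queries in the adjacency list model, which is optimal for planarity. Our main tool is a local algorithm that selects a subgraph of bounded treewidth from any graph, and that keeps almost all edges when the graph excludes a minor.

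## 1 Introduction

The cost of drawing a random edge from a graph with $n$ vertices and $m$ edges is now settled: $\Theta(n/\sqrt m)$ queries are necessary and sufficient [9]. It is less clear what random edges allow us to do. Kaufman, Krivelevich and Ron [16] used an edge sampler to carry bipartiteness testing from bounded-degree graphs to arbitrary graphs. We do this for one of the central theorems of the bounded-degree theory, the testability of minor-closed properties [2].

**The problem and the queries.** A property $\mathcal P$ is *monotone* if it is closed under taking subgraphs. It *excludes a minor* if, for some $r$, no graph in $\mathcal P$ has a $K_r$ minor. Every minor-closed property other than the class of all graphs satisfies both conditions. Examples are planarity, bounded genus and bounded treewidth. The property of being planar and 3-colorable also satisfies both.

A graph is *$\varepsilon$-far* from $\mathcal P$ if more than $\varepsilon m$ edges must be deleted to obtain a graph in $\mathcal P$. A *tester* accepts graphs in $\mathcal P$ and rejects $\varepsilon$-far graphs, each with probability at least $2/3$. It may ask for vertices, degrees and neighbors. Nothing is promised about the input.

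**New and earlier bounds.** Fix $\varepsilon>0$ and a monotone property that excludes a minor. We prove that it can be tested with

- $O(1)$ queries, if uniformly random edges are available (Theorem 14);
- $O(n/\sqrt m)$ expected queries without random edges, given a constant-factor estimate of $m$ (Theorem 15);
- $O(n/m)$ queries without random edges, given $m$ exactly (Theorem 15).

The last two bounds are tight for $m\le n/4$ whenever the property contains all matchings, as planarity does.

Earlier testers for minor-closed properties in this generality assume either bounded degree [2, 14, 17] or that the input is already known to exclude a minor [11]. To our knowledge, no sublinear tester for planarity of arbitrary graphs was known.

**The scope of the result.** Two-sided error is unavoidable, since a one-sided tester for cycle-freeness needs $\Omega(\sqrt n)$ queries. The excluded minor cannot be replaced by sparsity, since bipartiteness also needs $\Omega(\sqrt n)$ queries. Both bounds hold for regular graphs of degree three [13], where random edges give no extra power. Our constants depend very badly on $\varepsilon$ and $\mathcal P$. We leave open whether the dependence on $1/\varepsilon$ can be made polynomial.

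### 1.1 Technical overview

We first recall the bounded-degree tester, in the form given by Hassidim, Kelner, Nguyen and Onak [14].

#### 1.1.1 The tester for bounded degrees

A minor-free graph of bounded degree falls into components of constant size after a small fraction of its edges is deleted. A *partition oracle* computes such a deletion locally. The tester rejects if the oracle deletes many edges. Otherwise the input is close to a graph with small components, and a violation of $\mathcal P$ can be found by inspecting a few of them.

Without a degree bound this fails even for a star. No small set of edges breaks a star into small components.

#### 1.1.2 Removing the degree bound

We replace small components by bounded treewidth. Split the vertices into *levels* by degree, and discard a few vertices so that different levels have very different degrees. There may be $\Theta(\log n)$ levels, so we can afford neither an error per level nor a recursion through the levels.

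Each vertex $v$ runs a constant number of random walks and records where they first reach a higher level. Call this list $U(v)$. In a minor-free graph, most vertices can reach fewer than $r$ higher vertices in this way. The key point is that this bound does not depend on the number or length of the walks. So along a rapidly growing sequence of sample sizes, the list of a typical vertex changes at most $r$ times. At a random sample size it is *stable*: far more sampling would add nothing.

Stable lists fit together. Suppose $v,w\in U(u)$. The two walks from $u$ form a longer walk from $v$ to $w$. If $w$ is higher than $v$, then $v$ would find $w$ by sampling more, so stability gives $w\in U(v)$. If they have the same level, a similar argument gives $U(v)=U(w)$. Pairs of the second kind form an auxiliary graph of bounded degree, which we cut into small clusters as in [14]. We then discard every vertex and edge for which these conclusions fail. What remains has an elimination ordering of bounded width, whatever the input is.

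The tester rejects if many edges are discarded. Otherwise the input is close to bounded treewidth, and hence to bounded treedepth. In that case a short random exploration finds a violation of $\mathcal P$.

### 1.2 Related work

The model of general graphs is due to Parnas and Ron [20] and Kaufman, Krivelevich and Ron [16]. Random edge queries were introduced by Aliakbarpour et al. [1]. They were simulated approximately by Eden and Rosenbaum [10] and exactly by Eden, Narayanan and Tětek [9]. Eden, Levi and Ron [8] test bounded arboricity in general graphs.

For bounded degrees, the tester of [2] was simplified in [14]. Kumar, Seshadhri and Stolman [17] obtained polynomial dependence on $1/\varepsilon$.

For unbounded degrees, a line of work assumes that the input is planar or minor-free. Under this promise, a constant number of queries suffices for bipartiteness [3], subgraph-freeness [4] and every monotone property [11]. Humeau et al. [15] extend the second result to classes of bounded expansion. Further results assume that the input is a forest [18] or outerplanar [21].

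The second stage of our tester follows this line. The reduction to finitely many forbidden subgraphs is that of Esperet and Norin [11], and Lemma 13 adapts ideas from [4, 15]. The new part is Section 3, which lets us verify a consequence of the promise instead of assuming it.

## 2 Preliminaries

**The query model.** The input $G$ is a simple graph with $m\ge1$ edges, and $n$ is known. The *adjacency list model* has three queries:

- **Vertex:** return the $i$-th vertex.
- **Degree:** return the degree $d(v)$ of $v$.
- **Neighbor:** return the $j$-th neighbor of $v$.

An **edge query** returns an independent, uniformly random edge. We assume that $\mathcal P$ contains all edgeless graphs, as otherwise it is finite.

**Weights.** Degrees always refer to $G$. For a vertex set $X$, its *volume* is $\operatorname{vol}(X)=\sum_{v\in X}d(v)$ and its *weight* is $\pi(X)=\operatorname{vol}(X)/2m$. At most $2\pi(X)m$ edges meet $X$. If a random walk starts from the distribution $\pi$, then each of its vertices has distribution $\pi$.

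**Width and depth.** Suppose the vertices of a graph can be ordered so that the later neighbors of each vertex form a clique of size at most $w$. Then the graph and its subgraphs have treewidth at most $w$, and so have no $K_{w+2}$ minor.

A graph has *treedepth* at most $T$ if there is a rooted forest on its vertices, with depths in $\{1,\dots,T\}$, such that every edge joins a vertex to an ancestor. Every connected subgraph then contains a vertex that is an ancestor of all its other vertices.

## 3 Selecting a subgraph of bounded treewidth

In this section we fix $r\ge2$ and $0<\varepsilon\le1/2$, and we ignore isolated vertices. We begin with two known theorems and a consequence of each.

**Theorem 1** (Mader [19]). *There is $c_r\ge1$ such that every $K_r$-minor-free graph on $t$ vertices has at most $c_rt$ edges.*

**Theorem 2** (DeVos et al. [5], Dvořák and Sereni [7]; see also [11]). *For every $r$ and $\delta>0$ there is $T$ with the following property. In every $K_r$-minor-free graph with nonnegative vertex weights, one can delete vertices carrying at most a $\delta$ fraction of the weight so that the remaining graph has treedepth at most $T$.*

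**Corollary 3.** *Let $G$ be $K_r$-minor-free and let $A\subseteq V(G)$. Let $D_1,\dots,D_t$ be disjoint connected sets outside $A$, each with at least $r$ neighbors in $A$. Then $t\le c_r|A|$.*

*Proof.* We build a minor of $G$ on the vertex set $A$, starting with no edges. When we reach $D_i$, two of its neighbors in $A$ are not yet joined, since otherwise we would have a $K_r$ minor. Contract $D_i$ into one of them to add this edge. The final minor has $t$ edges, and Theorem 1 applies. ∎

**Corollary 4.** *For every $\delta>0$ there is an integer $C(\delta)\geq1$ with the following property. Every $K_r$-minor-free graph $G$ has a set $Y$ with $\pi(Y)\le\delta$ such that each connected subgraph $D$ of $G-Y$ satisfies*
$$\operatorname{vol}(D)\le C(\delta)\max_{v\in D}d(v).$$

*Proof.* By Theorem 2, there is a set $Y_1$ of weight at most $\delta/2$ such that $G-Y_1$ has treedepth at most $T$. Let $T_v$ consist of $v$ and its descendants in the forest, so that $\sum_v\pi(T_v)\le T$. Put $C=\lceil2T/\delta\rceil$ and $Y_2=\{v:\pi(T_v)>C\pi(v)\}$. Then $\pi(Y_2)\le\delta/2$. Take $Y=Y_1\cup Y_2$. A connected subgraph $D$ of $G-Y$ lies in $T_v$ for some $v\in D$, so $\operatorname{vol}(D)\le Cd(v)$. ∎

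Our first algorithm cuts an auxiliary graph $F$ into small pieces. The vertices of $F$ are vertices of $G$, and its maximum degree is at most $\Delta\geq1$. The algorithm is a weighted variant of the procedure in [14].

It maintains a set of *live* vertices. A set $X$ of at most $k$ live vertices is *good* if it is connected in $F$ and its live $F$-neighbors outside $X$ have total weight at most $\varepsilon\pi(X)$. Put $\Gamma=(\Delta+1)^{2k}$ and $\tau=\lceil3\Gamma\ln(1/\varepsilon)\rceil$.

> **Algorithm 1: Cut $F$ into pieces of size at most $k$**
>
> 1. Make all vertices of $F$ live, and set $Z=\emptyset$.
> 2. Repeat $\tau$ times:
>    - Activate each vertex independently with probability $1/\Gamma$.
>    - Each active vertex that lies in a good set, and has no other active vertex within $F$-distance $2k$, picks the lexicographically first good set containing it.
>    - For each picked set $X$, add its live neighbors outside $X$ to $Z$. These neighbors and the vertices of $X$ stop being live.
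> 3. Add all live vertices to $Z$ and return $Z$.

**Lemma 5.** *Every component of $F-Z$ has at most $k$ vertices. Whether $v\in Z$ depends only on the ball of radius $3k\tau$ around $v$ in $F$, including its weights and coins. If every component of $F-Z^*$ has at most $k$ vertices, then*
$$\mathbb E\,\pi(Z)\le2\varepsilon+2\Delta\pi(Z^*)/\varepsilon.$$

*Proof.* A picked set and its neighbors lie within distance $k$ of the vertex that picked it. So the sets picked in one round do not interact, and the components of $F-Z$ are exactly the picked sets. One round looks to distance at most $3k$, which gives the second claim.

Step 2 adds weight at most $\varepsilon$ to $Z$, because the picked sets are good and disjoint. It remains to bound the weight added in Step 3.

Let $L$ be the live set at the start of a round. The components of $F[L\setminus Z^*]$ have size at most $k$, and their live outside neighbors lie in $Z^*$. Each vertex of $Z^*$ is adjacent to at most $\Delta$ components. So the components that are not good have total weight at most $\Delta\pi(Z^*)/\varepsilon$. The live vertices in no good set therefore have weight at most $b=2\Delta\pi(Z^*)/\varepsilon$.

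Every other live vertex picks a set with probability at least $\Gamma^{-1}(1-\Gamma^{-1})^{\Gamma-1}\ge1/(3\Gamma)$. Hence the new live set $L'$ satisfies
$$\mathbb E[\pi(L')\mid L]-b\le\Big(1-\frac1{3\Gamma}\Big)(\pi(L)-b).$$
After $\tau$ rounds, the expected live weight is at most $b+\varepsilon$. ∎

We now prepare the main algorithm. Its constants depend only on $r$ and $\varepsilon$, and are chosen in the following order:
$$M=\lceil1/\varepsilon\rceil,\qquad I=\lceil r/\varepsilon\rceil,\qquad s_0=1,\qquad s_{i+1}=Is_i^6,\qquad S=s_I,$$
$$\delta=\frac{\varepsilon}{8S^7},\qquad K=\Big\lceil\frac{2c_rC(\delta)}{\delta}\Big\rceil,\qquad N=S\,C(\delta)K^M,\qquad \delta'=\frac{\varepsilon^2}{4N^4},\qquad k=C(\delta')K^M.$$
Note that $s_{i+1}\ge3s_i$ and $K\ge2$.

**Levels.** Given a shift $a\in\{0,\dots,M-1\}$, put $g(v)=\lfloor\log_Kd(v)\rfloor+a$. A vertex is *skipped* if $M$ divides $g(v)$. Otherwise its *level* is $\lambda(v)=\lfloor g(v)/M\rfloor$. With $\theta_\ell=K^{(\ell+1)M-a}$, every vertex $v$ of level $\ell$ satisfies
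$$K\theta_{\ell-1}\le d(v)<\theta_\ell=K^M\theta_{\ell-1}.\tag{1}$$

**Valleys.** A *valley* is a walk $x_0,\dots,x_j$ in $G$, with $j\ge1$ and no skipped vertex, such that $\lambda(x_0)\le\lambda(x_j)$ and all inner vertices have level at most $\lambda(x_0)$. It is *rising* if $\lambda(x_0)<\lambda(x_j)$, and *flat* otherwise. A walk has at most one initial segment that is a rising valley.

> **Algorithm 2: Select a subgraph $G^\circ$ of $G$**
>
> 1. Choose $a\in\{0,\dots,M-1\}$ and $i\in\{0,\dots,I-1\}$ uniformly. Put $s=s_i$ and $s'=s_{i+1}$.
> 2. Each vertex $v$ draws $N$ independent random walks of length $N$ from $v$ in $G$.
>    - For $t\le S$, let $U_t(v)$ be the set of last vertices of rising valleys of length at most $t$ that are initial segments of its first $t$ walks. Put $U(v)=U_s(v)$ and $U'(v)=U_{s'}(v)$.
>    - Let $B(v)$ be the set of last vertices of flat valleys that are initial segments of any of its walks.
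> 3. Form a graph $F$ on the unskipped vertices. Join distinct $v,w$ if $w\in B(v)$, $v\in B(w)$ and $U(v)=U(w)$. Run Algorithm 1 on $F$ with $\Delta=N^2$ to obtain $Z$.
> 4. Classify the unskipped vertices and their pairs:
>    - $v$ is *stable* if $U(v)=U'(v)$;
>    - $\{v,w\}$ is *linked* if $w\in U(v)$, or $v\in U(w)$, or $vw\in E(F)$;
>    - a pair of distinct stable vertices is *broken* if it is not linked;
>    - $u$ is *torn* if $U(u)$ contains a broken pair.
> 5. A vertex *survives* if it is unskipped, stable, not torn and not in $Z$. Keep an edge of $G$ if its endpoints survive and are linked.

We never run this algorithm on the whole graph. We evaluate it at single edges, and draw its random choices when they are first needed.

**Lemma 6.** *For every graph $G$ and all random choices, $G^\circ$ has treewidth at most $k+S$. Whether a given edge is kept can be decided with $O_{r,\varepsilon}(1)$ degree and neighbor queries.*

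*Proof.* Call the components of $F-Z$ *clusters*. A cluster has at most $k$ vertices, and they all have the same level and the same list $U$.

Define a graph $G^+$ on the survivors. Join $v$ and $w$ if they share a cluster, or $w\in U(v)$, or $v\in U(w)$. Any two linked survivors are adjacent in $G^+$, so $G^+$ contains all edges of $G^\circ$.

Order the survivors by increasing level. The later neighbors of $v$ lie in its cluster or in $U(v)$, so there are at most $k+S$ of them. They form a clique:

- Two survivors in the cluster of $v$ are adjacent.
- A survivor in that cluster has the list $U(v)$, so it is adjacent to every survivor in $U(v)$.
- Two survivors in $U(v)$ are stable, and $v$ is not torn, so they are linked.

This proves the bound on treewidth.

The sets $U(v)$, $U'(v)$ and $B(v)$ take $O(N^2)$ queries to compute. The $F$-neighbors of $v$ lie in $B(v)$, so they too can be listed with a constant number of queries. By Lemma 5, the same holds for membership in $Z$; testing whether a set is good requires only degrees. Steps 4 and 5 inspect a constant number of these objects. ∎

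For the rest of the section, $G$ is $K_r$-minor-free. The next lemma says that the valleys from a typical vertex have few possible endpoints.

**Lemma 7.** *Fix the shift $a$. There is a set $X$ with $\pi(X)\le2\delta$, and there are sets $R(v)$ and $R'(v)$ with $|R(v)|<r$ and $|R'(v)|\le C(\delta)K^M$, such that the following holds. Every valley that starts at $v$ and avoids $X$ ends in $R(v)$ if it is rising, and in $R'(v)$ if it is flat.*

*Proof.* Take $Y$ from Corollary 4 with parameter $\delta$, and write $C=C(\delta)$. Let $\mathcal D_\ell$ be the family of components of the subgraph induced by the vertices outside $Y$ of level at most $\ell$. By (1), each has volume at most $C\theta_\ell$.

Let $A_\ell$ be the set of vertices of level greater than $\ell$. Call a member of $\mathcal D_\ell$ *crowded* if it has at least $r$ neighbors in $A_\ell$. By Corollary 3, at most $c_r|A_\ell|$ members are crowded. Summed over all levels, their volume is at most
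$$c_rC\sum_{\ell\geq0}|A_\ell|\theta_\ell
=c_rC\sum_{w\text{ unskipped}}\ \sum_{0\le\ell<\lambda(w)}\theta_\ell
\le c_rC\sum_w\frac{2d(w)}K\le\delta\cdot2m.$$
The middle inequality uses (1) and the geometric growth of $\theta_\ell$.

For an unskipped $v\notin Y$, let $D(v)$ be its component in $\mathcal D_{\lambda(v)}$. Let $X$ consist of $Y$ and all $v$ for which $D(v)$ is crowded. Then $\pi(X)\le2\delta$.

For an unskipped $v\notin X$, let $R(v)$ be the set of neighbors of $D(v)$ in $A_{\lambda(v)}$. Let $R'(v)$ be the set of vertices of level $\lambda(v)$ in $D(v)$; by (1) there are at most $CK^M$ of them. For all other $v$, let both sets be empty. A valley from $v$ that avoids $X$ stays in $D(v)$, except for its last vertex if it is rising. ∎

For a walk $\omega=(x_0,\dots,x_j)$, let $P(\omega)$ be the probability that a random walk from $x_0$ begins with $\omega$. Put
$$\mu(\omega)=\pi(x_0)P(\omega)=\frac1{2m}\prod_{0<t<j}\frac1{d(x_t)}.$$
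This is a probability distribution on the walks of each length $j\ge1$, and it is invariant under reversal.

In the next two lemmas, $a$ and $i$ are fixed. Probabilities refer to the walks drawn in Step 2, and sums range over valleys $\omega=(x_0,\dots,x_j)$ of length exactly $j$.

**Lemma 8.** *Put $\beta=2\varepsilon/s^6$. For $1\le j\le3s$,*
$$\sum_{\omega\text{ rising}}\mu(\omega)\Pr[x_j\notin U'(x_0)]\le\beta
\qquad\text{and}\qquad
\sum_{\omega\text{ flat}}\mu(\omega)\Pr[x_j\notin B(x_0)]\le\beta.$$

*Proof.* The walks that meet the set $X$ of Lemma 7 contribute at most $2\delta(j+1)\le8s\delta\le\varepsilon/s^6$ to either sum.

Consider the other rising valleys from a fixed vertex $v$. They end in $R(v)$. Let $p_w$ be the probability that a random walk of length $j$ from $v$ is a rising valley ending at $w$. Since $j\le s'$, we have $\Pr[w\notin U'(v)]\le(1-p_w)^{s'}$. So these valleys contribute at most
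$$\pi(v)\sum_{w\in R(v)}p_w(1-p_w)^{s'}\le\pi(v)\,\frac r{s'}\le\pi(v)\,\frac{\varepsilon}{s^6}.$$
Summing over $v$ proves the first bound.

For flat valleys, use $R'(v)$ and all $N$ walks. The factor $r/s'$ becomes $C(\delta)K^M/N=1/S\le\varepsilon/s^6$. ∎

**Lemma 9.** *For $1\le j\le2s$,*
$$\sum_{\omega}\mu(\omega)\Pr[\{x_0,x_j\}\text{ is broken}]\le10\varepsilon/s^4.$$

*Proof.* If a rising valley has broken ends, then $x_j\notin U(x_0)=U'(x_0)$. By Lemma 8, rising valleys contribute at most $\beta$.

If a flat valley has broken ends, then $x_0\ne x_j$ and one of the following four events occurs:
$$x_j\notin B(x_0),\qquad x_0\notin B(x_j),\qquad U(x_j)\not\subseteq U'(x_0),\qquad U(x_0)\not\subseteq U'(x_j).$$
Indeed, if none occurs, then stability gives $U(x_0)=U(x_j)$, and so $x_0x_j\in E(F)$. By Lemma 8 and reversal, the first two events contribute at most $\beta$ each.

Consider the third event. The walks drawn by $x_0$ and $x_j$ are independent. A union bound over the first $s$ walks of $x_j$ gives
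$$\Pr[U(x_j)\not\subseteq U'(x_0)]\le s\sum_{\omega'}P(\omega')\Pr[\operatorname{end}(\omega')\notin U'(x_0)],$$
where $\omega'$ ranges over the rising valleys from $x_j$ of length at most $s$. The concatenation $\omega\omega'$ is a rising valley from $x_0$ of length at most $3s$, and $\mu(\omega)P(\omega')=\mu(\omega\omega')$. Apply Lemma 8 to each of the $s$ possible lengths of $\omega'$. The third event contributes at most $s^2\beta$, and by reversal so does the fourth.

The total is at most $(3+2s^2)\beta\le10\varepsilon/s^4$. ∎

We can now show that little is discarded.

**Theorem 10.** *On every graph $G$, Algorithm 2 defines a subgraph $G^\circ$ of treewidth $O_{r,\varepsilon}(1)$. Whether an edge belongs to $G^\circ$ can be decided with $O_{r,\varepsilon}(1)$ queries. If $G$ is $K_r$-minor-free, then the expected number of edges outside $G^\circ$ is at most $52\varepsilon m$.*

*Proof.* The first two claims are Lemma 6. For the third, we bound the expected weight of each kind of vertex that does not survive. Let $u$ be drawn from $\pi$.

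*Skipped vertices.* Every vertex is skipped with probability $1/M\le\varepsilon$.

*Unstable vertices.* Fix $a$, and take $X$ from Lemma 7. The first $S$ walks of $u$, truncated to $S$ steps, meet $X$ with probability at most $2\delta S(S+1)\le\varepsilon$. If they avoid $X$, then
$$U_{s_0}(u)\subseteq U_{s_1}(u)\subseteq\dots\subseteq U_{s_I}(u)\subseteq R(u).$$
Fewer than $r$ of these inclusions are strict, and $i$ is independent of the walks. So $u$ is unstable with probability at most $\varepsilon+r/I\le2\varepsilon$.

*Torn vertices.* Fix $a$ and $i$. If $u$ is torn, then two of its first $s$ walks begin with rising valleys $\omega',\omega''$ of length at most $s$ whose last vertices form a broken pair. Name them so that the last vertex of $\omega'$ has level at most that of $\omega''$. Reversing $\omega'$ and appending $\omega''$ gives a valley $\omega$ of length at most $2s$, and
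$$\pi(u)P(\omega')P(\omega'')=\mu(\omega).$$
Whether the ends of $\omega$ are broken depends only on the walks drawn by those two vertices. Both differ from $u$, so this event is independent of the walks of $u$. There are at most $s^2$ ordered choices of the two walks and $s^2$ choices of the two lengths. By Lemma 9, $u$ is torn with probability at most $10\varepsilon$.

*Vertices in $Z$.* Take $Y'$ from Corollary 4 with parameter $\delta'$. Let $Z^*$ be the set of vertices of $F$ whose walks meet $Y'$. Then $\mathbb E\,\pi(Z^*)\le N(N+1)\delta'\le2N^2\delta'$.

Consider a component of $F-Z^*$, say of level $\ell$. The ends of each of its edges are joined by a flat valley that avoids $Y'$. So the component lies in a connected subgraph of $G-Y'$ whose degrees are all below $\theta_\ell$. That subgraph has volume at most $C(\delta')\theta_\ell$, so by (1) the component has at most $k$ vertices. Lemma 5 gives
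$$\mathbb E\,\pi(Z)\le2\varepsilon+4N^4\delta'/\varepsilon=3\varepsilon.$$

In total, the vertices that do not survive have expected weight at most $16\varepsilon$. They meet at most $32\varepsilon m$ edges in expectation. Any other discarded edge is a broken pair, and one of its orientations is a valley of length one, with $\mu=1/2m$. By Lemma 9, the expected number of such edges is at most $20\varepsilon m$. ∎

## 4 Testing a property

We need two further known results.

**Theorem 11** (Ding [6]). *For every $L$, the graphs with no path on $L$ vertices are well-quasi-ordered by the subgraph relation.*

A graph of treedepth at most $T$ has no path on $2^T$ vertices. Hence, for a monotone $\mathcal P$, there are only finitely many subgraph-minimal graphs outside $\mathcal P$ of treedepth at most $T$.

**Theorem 12** (Eden, Narayanan and Tětek [9]). *Given a constant-factor estimate of $m$, an exactly uniform edge can be sampled in the adjacency list model with $O(n/\sqrt m)$ expected queries.*

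In one *round of exploration*, we draw a uniform edge, and we also draw a uniform neighbor of every vertex seen so far. A constant number of rounds takes a constant number of queries.

**Lemma 13.** *Let $H$ be a graph with at least one edge and no isolated vertices. For every $T$ and $\gamma>0$ there is $Q$ with the following property. Suppose a subgraph of $G$ of treedepth at most $T$ contains $\gamma m$ edge-disjoint copies of $H$. Then $Q$ rounds of exploration see a copy of $H$ with probability at least $9/10$.*

*Proof.* Let $h=|V(H)|$, and fix a forest of depth at most $T$ for the subgraph. Color the vertices of $G$ at random with the vertices of $H$. Some coloring gives, for an $h^{-h}$ fraction of the copies, color $x$ to the image of every $x\in V(H)$. Among these copies, a $T^{-h}$ fraction agree on the depth $t(x)$ of the image of each $x$. Keep only those. There are at least $\gamma'm$ of them, where $\gamma'=\gamma(hT)^{-h}$.

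Put $\eta=\gamma'/4$. While some vertex $v$ lies in at least one but fewer than $\eta d(v)$ copies, discard these copies. At most $2\eta m$ copies are discarded, so at least $\gamma'm/2$ remain. Let $G^*$ be their union.

Suppose $v\in V(G^*)$ has color $x$, and $xy\in E(H)$. The copies are edge-disjoint, so at least $\eta d(v)$ edges of $G^*$ lead from $v$ to color $y$. A random neighbor query at $v$ therefore follows such an edge with probability at least $\eta$. We call this a *step to color $y$*.

Let $J$ be a connected induced subgraph of $H$. It has a unique vertex $x$ that minimizes $t(x)$, since its copies are connected. We claim the following.

> Let $v\in V(G^*)$ have a color in $J$, and let $v^*$ be its ancestor at depth $t(x)$, possibly $v$ itself. Starting from $v$, at most $3h|V(J)|$ steps reveal a properly colored copy of $J$ that contains $v^*$ and lies in the subtree of $v^*$.

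We use induction on $|V(J)|$. Two adjacent vertices of depth at least $t(x)$ have the same ancestor at depth $t(x)$. So if we take steps along a path in $J$ from the color of $v$ to $x$, we arrive at $v^*$.

For each component $J'$ of $J-x$, step from $v^*$ to a color in $J'$ and apply induction. This reveals a copy of $J'$ in the subtree of $v^*$. For each neighbor $y$ of $x$ in $J'$, step from the image of $y$ to color $x$. This step reaches an ancestor at depth $t(x)$, which must be $v^*$. So we see all the required edges. Vertices with different colors are distinct, so we have a copy of $J$. We used at most $3h$ steps outside the recursive calls, which proves the claim.

For each component $J$ of $H$, a uniform edge lies in $G^*$ and has colors in $J$ with probability at least $\eta$. Start from such an edge and apply the claim. The copies of different components have different colors, so together they form a copy of $H$. Thus, whatever was seen before, the next $4h^2$ rounds reveal a copy of $H$ with probability at least $\eta^{4h^2}$. Take $Q=4h^2\lceil3\eta^{-4h^2}\rceil$. ∎

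The tester first estimates how much Algorithm 2 discards, and then explores. The constant $Q$ is fixed in the proof below.

> **Algorithm 3: Test a monotone property $\mathcal P$ that excludes $K_r$ as a minor**
>
> 1. Draw $\Theta(1/\varepsilon)$ uniform edges. For each, use fresh randomness to decide whether Algorithm 2, run with parameter $\varepsilon/312$, keeps it.
> 2. Reject if more than an $\varepsilon/4$ fraction of these edges are discarded.
> 3. Perform $Q$ rounds of exploration.
> 4. Accept if and only if the graph on $V(G)$ formed by the edges seen in Step 3 is in $\mathcal P$.

**Theorem 14.** *Let $\mathcal P$ be a monotone property that excludes a minor, and let $0<\varepsilon<1$. Then $\mathcal P$ can be tested on arbitrary graphs with $O_{\mathcal P,\varepsilon}(1)$ edge, degree and neighbor queries.*

*Proof.* Let $\rho$ be the expected fraction of edges discarded by Algorithm 2. The trials in Step 1 are independent, and each discards its edge with probability $\rho$. By the Chernoff bound, Step 2 rejects with probability at most $1/10$ if $\rho\le\varepsilon/6$, and with probability at least $9/10$ if $\rho>\varepsilon/3$.

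If $G\in\mathcal P$, then $\rho\le\varepsilon/6$ by Theorem 10. Step 4 accepts because $\mathcal P$ is monotone.

Now let $G$ be $\varepsilon$-far from $\mathcal P$. We may assume that $\rho\le\varepsilon/3$. Then some outcome of Algorithm 2 is a subgraph $G_1$ that misses at most $\varepsilon m/3$ edges and has treewidth at most a constant $W$.

The graph $G_1$ has no $K_{W+2}$ minor. Apply Theorem 2 to it with the weights $\pi$ and $\delta=\varepsilon/6$, and delete the edges at the resulting vertex set. We obtain a spanning subgraph $G_2$ of $G$ that misses at most $2\varepsilon m/3$ edges and has treedepth at most a constant $T$. More than $\varepsilon m/3$ edges must be deleted from $G_2$ to reach $\mathcal P$.

Let $\mathcal H$ be the family of subgraph-minimal graphs outside $\mathcal P$ of treedepth at most $T$. It is finite by Theorem 11. Let $h$ be the largest number of vertices of a member. We may assume $n\ge h$, since otherwise the tester can read the whole graph. For $H\in\mathcal H$, let $H^-$ be $H$ without its isolated vertices. A graph on $n$ vertices contains $H$ if and only if it contains $H^-$.

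Take a maximal family of edge-disjoint copies in $G_2$ of the graphs $H^-$. Deleting their edges leaves a graph in $\mathcal P$, so they have more than $\varepsilon m/3$ edges in total. Hence a single $H^-$ has at least $\gamma m$ edge-disjoint copies in $G_2$, where $\gamma=\varepsilon/(3h^2|\mathcal H|)$.

Choose $Q$ large enough for Lemma 13 with these $T$ and $\gamma$ and every graph $H^-$. With probability at least $9/10$, Step 3 sees a copy of $H^-$, and Step 4 rejects. All the constants depend only on $\mathcal P$ and $\varepsilon$, and so does the number of queries. ∎

Finally, we remove the edge queries.

**Theorem 15.** *Let $\mathcal P$ and $\varepsilon$ be as in Theorem 14. In the adjacency list model, $\mathcal P$ can be tested with*

1. *$O_{\mathcal P,\varepsilon}(n/\sqrt m)$ expected queries, given a constant-factor estimate of $m$;*
2. *$O_{\mathcal P,\varepsilon}(n/m)$ queries, given $m$ exactly.*

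*If $\mathcal P$ contains all matchings and $\varepsilon\le1/4$, then both bounds are optimal for all sufficiently large $m\le n/4$.*

*Proof.* For the first bound, answer each edge query using Theorem 12.

For the second, reject at once if $m>c_rn$. Amplify the tester of Theorem 14 to error $1/10$, and let $q$ bound its number of edge queries. Put $\xi=1/(100q)$ and $D=\lceil2c_r/\xi\rceil$. Call an edge *light* if it has an endpoint of degree at most $D$. Fewer than $2m/D$ vertices have larger degree. So by Theorem 1, if $G\in\mathcal P$ then at least a $1-\xi$ fraction of its edges are light.

In one *trial*, choose a uniform vertex $v$ and a uniform $j\in\{1,\dots,D\}$. If $j\le d(v)\le D$, find the $j$-th neighbor $w$ of $v$. Return $vw$ with probability $1/2$ if $d(w)\le D$, and with probability $1$ otherwise. Every light edge is returned with probability $1/(nD)$.

Since $m$ is known, $O(n/m)$ trials estimate the fraction of light edges to within $\xi$, with probability at least $0.99$. Reject if the estimate is below $1-2\xi$. If it is accurate and we continue, a uniform light edge is within total variation distance $3\xi$ of a uniform edge. Another $O(n/m)$ trials supply $q$ uniform light edges with probability at least $0.99$; reject if they do not. Use these edges to answer the edge queries. The total error is at most $0.1+0.02+3\xi q<1/3$.

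The lower bounds use the standard hidden clique, as in [9]. Let $G_0$ be a matching with $m$ edges on $n$ vertices. Add a clique on $\lceil\sqrt{2m}\rceil+1$ randomly chosen isolated vertices of $G_0$. For large $m$, the new graph has between $2m$ and $3m$ edges, and by Theorem 1 it is $1/4$-far from $\mathcal P$. The estimate $3m$ is valid for both graphs. They give the same answers until the tester queries a vertex of the clique, which takes $\Omega(n/\sqrt m)$ queries.

If $m$ is known exactly, compare a matching with a graph that consists of a largest possible clique and a few further edges, both with $m$ edges and randomly labeled vertices. Each has at most $2m$ non-isolated vertices, and finding one takes $\Omega(n/m)$ queries. ∎

As observed in [9], the estimate of $m$ in the first bound can be computed with Feige's algorithm [12]. This has the same expected cost and adds a small constant to the failure probability.

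## References

[1] M. Aliakbarpour, A. S. Biswas, T. Gouleakis, J. Peebles, R. Rubinfeld and A. Yodpinyanee. Sublinear-time algorithms for counting star subgraphs via edge sampling. *Algorithmica* 80, 2018.

[2] I. Benjamini, O. Schramm and A. Shapira. Every minor-closed property of sparse graphs is testable. STOC 2008; *Advances in Mathematics* 223, 2010.

[3] A. Czumaj, M. Monemizadeh, K. Onak and C. Sohler. Planar graphs: random walks and bipartiteness testing. FOCS 2011.

[4] A. Czumaj and C. Sohler. A characterization of graph properties testable for general planar graphs with one-sided error (it's all about forbidden subgraphs). FOCS 2019.

[5] M. DeVos, G. Ding, B. Oporowski, D. P. Sanders, B. Reed, P. Seymour and D. Vertigan. Excluding any graph as a minor allows a low tree-width 2-coloring. *Journal of Combinatorial Theory, Series B* 91, 2004.

[6] G. Ding. Subgraphs and well-quasi-ordering. *Journal of Graph Theory* 16, 1992.

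[7] Z. Dvořák and J.-S. Sereni. On fractional fragility rates of graph classes. *Electronic Journal of Combinatorics* 27, 2020.

[8] T. Eden, R. Levi and D. Ron. Testing bounded arboricity. SODA 2018.

[9] T. Eden, S. Narayanan and J. Tětek. Sampling an edge in sublinear time exactly and optimally. SOSA 2023.

[10] T. Eden and W. Rosenbaum. On sampling edges almost uniformly. SOSA 2018.

[11] L. Esperet and S. Norin. Testability and local certification of monotone properties in minor-closed classes. ICALP 2022.

[12] U. Feige. On sums of independent random variables with unbounded variance and estimating the average degree in a graph. *SIAM Journal on Computing* 35, 2006.

[13] O. Goldreich and D. Ron. Property testing in bounded degree graphs. *Algorithmica* 32, 2002.

[14] A. Hassidim, J. A. Kelner, H. N. Nguyen and K. Onak. Local graph partitions for approximation and testing. FOCS 2009.

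[15] S. Humeau, M. M. Kanté, D. Mock, T. Picavet and A. Vigny. Testing H-freeness on sparse graphs, the case of bounded expansion. Preprint, 2025.

[16] T. Kaufman, M. Krivelevich and D. Ron. Tight bounds for testing bipartiteness in general graphs. *SIAM Journal on Computing* 33, 2004.

[17] A. Kumar, C. Seshadhri and A. Stolman. Random walks and forbidden minors II. STOC 2019.

[18] M. Kusumoto and Y. Yoshida. Testing forest-isomorphism in the adjacency list model. ICALP 2014.

[19] W. Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. *Mathematische Annalen* 174, 1967.

[20] M. Parnas and D. Ron. Testing the diameter of graphs. *Random Structures & Algorithms* 20, 2002.

[21] P. Peng and K. Yu. Testing induced-subgraph freeness in outerplanar graphs under the random-neighbor oracle. arXiv:2609.39656, 2026.
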